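\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\J}{{\mathbb J}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\logep}{{|\log\e|}}
\newcommand{\Wdot}{\dot W^{-1,1}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Defect motion with backflow]{Nematic defect motion with backflow\\ and critically-scaled inhomogeneities}
\author{Claude}
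\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the motion of point defects in the planar Ginzburg-Landau model of nematic flow as the core size $\e$ tends to zero, without smoothing the velocity. The defects are material points of the fluid, and the elastic force on each of them balances the pull of a background of size $\logep^{-1}$. The limit system has a unique solution in the energy class. The results cover the Lin-Liu system and the corotational Beris-Edwards system, passive or active, up to the first collision.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns point defects in a planar nematic liquid crystal that is free to flow. The order parameter $u:\Omega\to\C$ and the velocity $v:\Omega\to\R^2$ satisfy
\begin{equation}\label{e:sys}
\left\{\begin{aligned}
&\p_tu+v\cdot\nabla u-\xi(\curl v)\,iu=h:=\dv(\eta_\e^2\nabla u)+\frac{\eta_\e^2}{\e^2}(1-|u|^2)u,\\
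&\p_tv+v\cdot\nabla v-\nu\Delta v+\nabla p=-(h,\nabla u)-\xi\nabla^\perp(iu,h)+\dv\Sigma(u),\\
&\dv v=0\ \text{ in }\Omega,\qquad u=g,\ v=0\ \text{ on }\p\Omega .
\end{aligned}\right.
\end{equation}
Here $\Omega\subset\R^2$ is smooth, bounded and simply connected, $(b,c)=\operatorname{Re}(b\bar c)$, $x^\perp=(-x_2,x_1)$ and $\nabla^\perp=(-\p_2,\p_1)$. The constants $\nu>0$, $\xi\in\R$ and the smooth maps $g:\p\Omega\to S^1$, $\Sigma:\C\to\R^{2\times2}$ do not depend on $\e$.

Defects are the zeros of $u$ around which its phase winds. We study $n$ defects of degrees $d_j=\pm1$ at positions $a_j(t)$, so that away from cores of size $\e$,
\[
u(x,t)\approx e^{i\phi(x,t)}\prod_{j=1}^n\Big(\frac{x-a_j(t)}{|x-a_j(t)|}\Big)^{d_j}.
\]

Three models are contained in \eqref{e:sys}. With $\eta_\e=1$, $\xi=0$ and $\Sigma=0$ it is the system of Lin and Liu \cite{LL} for a planar director. With $\xi=1$, and $u$ identified with a symmetric traceless matrix, it is the corotational Beris-Edwards system \cite{PZ}, whose defects are the $\pm\frac12$ disclinations. If moreover $\Sigma(u)$ is a multiple of that matrix, it describes an active nematic \cite{GBMM}. In all three the defects set the fluid in motion. This \emph{backflow} is seen in computations to change their speeds \cite{LW,TDY}.

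The natural conjecture is that $\dot a_j=v(a_j,t)$ in the limit $\e\to0$. The obstacle is that the energy only places $v$ in $L^2_tH^1_x$, and such a field has no value at a point. We prove the conjecture, and we identify the closed system that determines $v$ and the $a_j$.

\subsection{Background potential}

We give the elastic constant the critical inhomogeneity of Kurzke-Marzuola-Spirn \cite{KMS},
\[
\eta_\e^2=1+\frac{Q(x)}{\logep},\qquad Q\in C^\infty(\overline\Omega),
\]
and we set
\[
e_\e(u)=\frac12|\nabla u|^2+\frac1{4\e^2}(1-|u|^2)^2,\qquad E_\e(u)=\int_\Omega\eta_\e^2\,e_\e(u)\,dx .
\]
A core carries energy $\pi\logep$, so the background exerts on it a force $-\pi\nabla Q$, comparable to the forces between defects. The homogeneous case $Q=0$ is included.

\subsection{Conservation Laws}

Let $H$ and $V$ be the closures in $L^2$ and $H^1$ of the smooth, compactly supported, divergence-free fields. A \emph{solution} of \eqref{e:sys} is a pair with $|u|\le1$,
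\[
u\in C_tH^1\cap L^2_tH^2,\qquad v\in C_tH\cap L^2_tV
\]
on bounded time intervals, which satisfies the equations weakly and obeys
\begin{equation}\label{e:energy}
\frac d{dt}\Big(\frac12\|v\|^2+E_\e(u)\Big)+\nu\|\nabla v\|^2+\|h\|^2=-\int\Sigma(u):\nabla v .
\end{equation}
Unlabeled norms are those of $L^2(\Omega)$. We take such solutions as given; see \cite{LL,PZ} for their construction.

Let $\J$ be the matrix with $\J:\nabla\varphi=\curl\varphi$, and let $\nabla u\otimes\nabla u$ have entries $(\p_ku,\p_\ell u)$. Since
\[
(h,\nabla u)=\dv(\eta_\e^2\nabla u\otimes\nabla u)-\nabla(\eta_\e^2e_\e)+e_\e\nabla\eta_\e^2,
\]
every smooth $\varphi\in V$ satisfies
\begin{equation}\label{e:mom}
\begin{split}
\frac d{dt}\int v\cdot\varphi&=\int\big(v\otimes v-\nu\nabla v-\Sigma(u)+\xi(iu,h)\J+\eta_\e^2\nabla u\otimes\nabla u\big):\nabla\varphi\\
&\quad-\int\frac{e_\e(u)}{\logep}\,\nabla Q\cdot\varphi .
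\end{split}
\end{equation}
As in \cite{KMS}, we use test fields that are constant near the cores. The elastic stress is then sampled only where it is bounded, and the cores enter through the last term, which is of order one.

\subsection{Weak Topology}

We write $j(u)=(iu,\nabla u)$ and $J(u)=\frac12\curl j(u)$. The flat norm $\|\mu\|_{\Wdot}$ is the supremum of $\int\phi\,d\mu$ over $\phi\in W_0^{1,\infty}(\Omega)$ with $|\nabla\phi|\le1$. For a configuration $a=(a_1,\dots,a_n)$ let
\[
\mu_a=\pi\sum_jd_j\delta_{a_j},\qquad r_a=\frac18\min\Big\{\min_{i\ne j}|a_i-a_j|,\ \min_j\dist(a_j,\p\Omega)\Big\},
\]
and $\Omega_r(a)=\Omega\setminus\bigcup_j\overline{B_r(a_j)}$.

\begin{lem}\label{l:flat}
Let $\mu=\pi\sum m_i\delta_{x_i}$ with integers $m_i$ and $\sum|m_i|\le n$. If $\|\mu-\mu_a\|_{\Wdot}\le\pi r_a/4$, then $\mu=\mu_b$ for some $b$ with $\pi\sum|b_j-a_j|=\|\mu-\mu_a\|_{\Wdot}$.
\end{lem}

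\begin{proof}
Testing with $d_j(r_a-|x-a_j|)_+$ shows that each $B_{r_a}(a_j)$ contains an atom of sign $d_j$. This uses up the total mass, so $\mu=\mu_b$. The sum of these test functions gives one inequality, and the other is trivial.
\end{proof}

\subsection{Energy Expansion}

Write $\alpha_b(x)=\arg(x-b)$. If $\sum d_j=\deg g$, the canonical harmonic map of \cite{BBH} is $e^{i\theta_a}$, where $\theta_a-\sum d_j\alpha_{a_j}$ is harmonic and $e^{i\theta_a}=g$ on $\p\Omega$. It depends smoothly on $a$ away from the $a_j$. The renormalized energy is
\[
W(a)=\lim_{r\to0}\Big(\frac12\int_{\Omega_r(a)}|\nabla\theta_a|^2-\pi n\log\frac1r\Big).
\]
We use two known facts about sequences $\e\to0$.
\begin{enumerate}
\item[(F1)] If $\int e_\e(u_\e)\le(\pi n+o(1))\logep$, then a subsequence of $J(u_\e)$ converges in $\Wdot$ to $\pi\sum m_i\delta_{x_i}$, with integers $m_i$ and $\sum|m_i|\le n$. See \cite{JSo2}.
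\item[(F2)] If $J(u_\e)\to\pm\pi\delta_b$ in $\Wdot(B_r(b))$, then
\[
\liminf\Big(\int_{B_r(b)}e_\e(u_\e)-\pi\log\frac r\e\Big)\ge-C
\]
for an absolute constant $C$. See \cite[Theorem 1.3 and Lemma 6.8]{JSp}, and also \cite{AP,KMS}.
\end{enumerate}

\subsection{Discussion}

Without flow, Lin \cite{Lin} and Jerrard-Soner \cite{JSo1} showed that defects move only on the long time scale $\logep$. Pinning and prescribed currents were added in \cite{ST,KMS,DS}. With flow but bounded energy, which excludes defects, the limit $\e\to0$ was found by Kortum \cite{Ko} and Du-Huang-Wang \cite{DHW}. The flow around a moving disclination was analyzed formally by Kats-Lebedev-Malinin \cite{KLM}.

The closest rigorous work known to us is that of Gan-Hu-Lin \cite{GHL}. They proved that defects follow the flow in a modified system, in which transport is by a nonlocal average of the velocity. To our knowledge the problem has remained open without this averaging, even for the Lin-Liu system.

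From \cite{KMS} we take the critical scaling and the method of combining excess energy bounds with test functions adapted to the cores. That method goes back to \cite{CJ,LX}. The new ingredient is Proposition~\ref{p:key}. It shows that the phase equation and the momentum equation together force $v$ to have a trace on the defect paths.

\subsection{Results}

We first describe the limit system. The symbol $C_w$ denotes weak continuity in time.

\begin{defn}\label{d:weak}
A \emph{weak solution of the limit system} on $[0,T]$ is a triple $(a,u,v)$ with $a$ continuous, $r_{a(t)}>0$, and
\[
u=e^{i\theta},\quad\theta=\theta_a+\psi,\quad\psi\in C_wH^1_0\cap L^2_tH^2,\quad v\in C_wH\cap L^2_tV,
\]
such that
\begin{equation}\label{e:limu}
\p_tu+v\cdot\nabla u=iu\,(\Delta\psi+\xi\curl v)\quad\text{in }\mathcal D'(\Omega\times(0,T)),
\end{equation}
and
\begin{equation}\label{e:limv}
\begin{split}
&\iint v\cdot\p_t\varphi+\big(v\otimes v-\nu\nabla v-\Sigma(u)+\xi\Delta\psi\,\J+\nabla\theta\otimes\nabla\theta\big):\nabla\varphi\\
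&\qquad=\pi\sum_j\int\nabla Q(a_j)\cdot\varphi(a_j,t)\,dt
\end{split}
\end{equation}
for all divergence-free $\varphi\in C_c^\infty(\Omega\times(0,T))$ with $\nabla\varphi=0$ near the paths $\{(a_j(t),t)\}$.
\end{defn}

The definition contains no equation for $a$. The motion law will be a consequence of it. Our main result is the following.

\begin{thm}\label{t:main}
Let $r_{a^0}>0$, and let $(u_\e,v_\e)$ be solutions of \eqref{e:sys} whose initial data satisfy
\begin{equation}\label{e:data}
\begin{gathered}
\|J(u_\e^0)-\mu_{a^0}\|_{\Wdot}\to0,\qquad(u^0_\e,v^0_\e)\rightharpoonup(u^0,v^0)\ \text{ in }L^2,\\
\tfrac12\|v_\e^0\|^2+E_\e(u^0_\e)\le\pi n\logep+K
\end{gathered}
\end{equation}
for some constant $K$. Then there are $T_*\in(0,\infty]$ and a weak solution $(a,u,v)$ of the limit system on $[0,T_*)$, with data $(a^0,u^0,v^0)$, such that for every $T<T_*$,
\begin{equation}\label{e:conv}
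\sup_{t\le T}\Big(\|J(u_\e)-\mu_{a(t)}\|_{\Wdot}+\|u_\e-u\|\Big)+\int_0^T\|v_\e-v\|^2dt\to0
\end{equation}
as $\e\to0$. The paths belong to $H^1(0,T)$, and $\dot a_j=v(a_j,t)$ in the sense that
\begin{equation}\label{e:law}
\lim_{r\to0}\int_0^T\fint_{B_r(a_j(t))}|v(x,t)-\dot a_j(t)|^2\,dx\,dt=0 .
\end{equation}
If $T_*<\infty$, then $r_{a(t)}\to0$ as $t\to T_*$. If all $d_j$ are equal, then $T_*=\infty$.
\end{thm}

The excess energy need only be bounded, and no subsequence is taken. This rests on our second theorem. Set
\[
k_j=k_j(a_j)=\frac{d_j}2\nabla^\perp Q(a_j).
\]

\begin{thm}\label{t:limit}
Every weak solution of the limit system on $[0,T]$ satisfies $a\in H^1(0,T)$, the motion law \eqref{e:law}, and the force balance
\begin{equation}\label{e:balance}
\int_0^T\int_{B_{r_a}(a_j(t))}\frac{|\nabla\theta-d_j\nabla\alpha_{a_j}-k_j|^2}{|x-a_j|^2}\,dx\,dt<\infty .
\end{equation}
Two weak solutions with the same initial data coincide.
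\end{thm}

\begin{rem}
The elastic force on a defect is $-2\pi d_j$ times the rotated gradient of the regular part of the phase. Thus \eqref{e:balance} says that this force cancels $-\pi\nabla Q(a_j)$. The defects move nonetheless, and they do so without any rescaling of time; see Corollary~\ref{c:move}.
\end{rem}

\begin{rem}
We do not continue solutions through collisions, and we do not treat flow-aligning terms.
\end{rem}

\subsection{Properties of the reference phase}\label{s:ref}

For Theorem~\ref{t:limit} we replace $\theta_a$ by a phase that obeys the force balance. Fix a radial $\chi\in C_c^\infty(B_2)$ with $\chi=1$ on $B_1$, and fix $r_*>0$. For $r_a\ge r_*$ let $\theta_a^j=\theta_a-d_j\alpha_{a_j}$ and
\[
\vt_a=\theta_a+\sum_j\chi\Big(\frac{x-a_j}{r_*}\Big)\big[k_j\cdot(x-a_j)-\theta_a^j(x)+\theta_a^j(a_j)\big].
\]
In $B_{r_*}(a_j)$ we then have $\vt_a=d_j\alpha_{a_j}+k_j\cdot(x-a_j)+\theta^j_a(a_j)$. Let $\vt_a'[\lambda]$ be the derivative of $\vt_a$ with respect to $a$ in the direction $\lambda\in\R^{2n}$. It is single-valued, it vanishes on $\p\Omega$, and
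\begin{equation}\label{e:vtprime}
\vt_a'[\lambda]=-d_j\lambda_j\cdot\nabla\alpha_{a_j}+\text{an affine function of size }O(|\lambda|)\quad\text{in }B_{r_*}(a_j).
\end{equation}

Write $b\odot c=b\otimes c+c\otimes b$. For a phase $\vt$, the tensor $\nabla\vt\otimes\nabla\vt-\frac12|\nabla\vt|^2I$ has divergence $\Delta\vt\,\nabla\vt$. For $\vt=d\alpha_b+k\cdot x$, its flux through any circle centered at $b$ is $2\pi dk^\perp$. Hence, if $\varphi$ is divergence-free, compactly supported and constant near $b$, then
\begin{equation}\label{e:force}
\int(\nabla\alpha_b\odot k):\nabla\varphi=-2\pi k^\perp\cdot\varphi(b).
\end{equation}
Since $-2\pi d_jk_j^\perp=\pi\nabla Q(a_j)$, the same computation gives, for $\varphi\in V$ constant near each $a_j$,
\[
\int\nabla\vt_a\otimes\nabla\vt_a:\nabla\varphi-\pi\sum_j\nabla Q(a_j)\cdot\varphi(a_j)=-\int\Delta\vt_a\nabla\vt_a\cdot\varphi=\int\mathbb B_a:\nabla\varphi .
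\]
The tensor $\mathbb B_a$ can be taken smooth in $x$ and $a$, because $\Delta\vt_a$ vanishes near the defects. With $\Psi=\theta-\vt_a$, equation \eqref{e:limv} therefore reads $\iint v\cdot\p_t\varphi+\F:\nabla\varphi=0$, where
\begin{equation}\label{e:F}
\F=v\otimes v-\nu\nabla v-\Sigma(u)+\xi(\Delta\Psi+\Delta\vt_a)\J+\mathbb B_a+\nabla\Psi\otimes\nabla\Psi+\nabla\vt_a\odot\nabla\Psi .
\end{equation}

Let $\rho(x,t)=\min_j|x-a_j(t)|$. The linear part of the limit system, along a given path $a$, is
\begin{equation}\label{e:lin}
\left\{\begin{aligned}
&\frac d{dt}\int w\cdot\varphi=\int\big(-\nu\nabla w+\xi\Delta\phi\,\J+\nabla\vt_a\odot\nabla\phi+F\big):\nabla\varphi&&\text{for all }\varphi\in V,\\
&\p_t\phi+\vt_a'[\dot\beta]+w\cdot\nabla\vt_a=\Delta\phi+\xi\curl w+f&&\text{where }\rho>0 .
\end{aligned}\right.
\end{equation}
We consider it for $f,F\in L^2_{t,x}$ and unknowns
\[
w\in C_wH\cap L^2_tV,\quad\phi\in C_wH^1_0\cap L^2_tH^2,\quad\nabla\phi/\rho\in L^2_{t,x},\quad\beta\in H^1_t .
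\]
On an interval $[0,\delta]$ we put
\[
\mathcal N^2=\sup_t\big(\|w\|^2+\|\nabla\phi\|^2\big)+\int_0^\delta\big(\|\nabla w\|^2+\|\nabla^2\phi\|^2\big)dt .
\]
The next proposition is proved in Appendix~\ref{s:app}.

\begin{prop}\label{p:lin}
Let $a\in H^1(0,T)$ with $r_{a(t)}\ge r_*$. Every solution of \eqref{e:lin} has $(w,\phi)\in C_t(H\times H^1_0)$. Moreover, there are $\delta_0>0$ and $C$, independent of $f$, $F$ and $\delta$, such that every solution on $[0,\delta]$ with $\delta\le\delta_0$ and zero initial data satisfies
\[
\mathcal N+\|\dot\beta\|_{L^2_t}\le C\big(\|f\|_{L^2_{t,x}}+\|F\|_{L^2_{t,x}}\big).
\]
\end{prop}

\section{Excess Energy Control}

This section contains the two static estimates that we need. Throughout it, $\e\to0$ along a sequence, $|u_\e|\le1$, $u_\e=g$ on $\p\Omega$, and
\begin{equation}\label{e:static}
\|J(u_\e)-\mu_a\|_{\Wdot}\to0,\qquad E_\e(u_\e)\le\pi n\logep+K .
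\end{equation}

\begin{prop}\label{p:excess}
There is $C_0=C_0(n,Q)$ such that
\begin{equation}\label{e:outside}
\limsup\int_{\Omega_r(a)}e_\e(u_\e)\le\pi n\log\frac1r+K+C_0\qquad\text{for }r\le r_a,
\end{equation}
and $e_\e(u_\e)/\logep\rightharpoonup\pi\sum\delta_{a_j}$. Along a subsequence, $u_\e\to e^{i(\theta_a+\psi)}$ in $L^2(\Omega)$ and weakly in each $H^1(\Omega_r(a))$, where $\psi\in H^1_0(\Omega)$ and
\begin{equation}\label{e:psibound}
W(a)+\tfrac12\|\nabla\psi\|^2\le K+C_0 .
\end{equation}
In particular, $\liminf(E_\e(u_\e)-\pi n\logep)\ge W(a)-C_0$.
\end{prop}

\begin{proof}
1. We have $|E_\e(u_\e)-\int e_\e(u_\e)|\le\pi n\|Q\|_\infty+o(1)$. Subtracting the bounds (F2) on the discs $B_r(a_j)$ gives \eqref{e:outside}. Together with (F2), this also gives the limit of $e_\e/\logep$.

2. By \eqref{e:outside}, a subsequence converges weakly in each $H^1(\Omega_r(a))$ to an $S^1$-valued map $u$ with trace $g$. For $\phi$ compactly supported and equal to one near $a_j$, we pass to the limit in $\int\phi J(u_\e)=-\frac12\int\nabla^\perp\phi\cdot j(u_\e)$. This shows that $u$ has degree $d_j$ around $a_j$. Thus $\sum d_j=\deg g$ and $u=e^{i(\theta_a+\psi)}$, with $\psi$ single-valued and zero on $\p\Omega$.

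3. Write $\nabla\theta_a=S+R$ with $S=\sum d_j\chi((x-a_j)/r_a)\nabla\alpha_{a_j}$. The field $R$ is bounded and divergence-free. Integration over circles gives $\int_{\Omega_r(a)}S\cdot\nabla\psi=0$. So \eqref{e:outside} and the definition of $W$ imply, as $r\to0$,
\[
W(a)+\int_{\Omega_r(a)}\Big(\frac12|\nabla\psi|^2+R\cdot\nabla\psi\Big)\le K+C_0+o(1).
\]
Hence $\nabla\psi\in L^2$ and $\psi\in H^1_0(\Omega)$. Then $\int R\cdot\nabla\psi=0$, and \eqref{e:psibound} follows. For the last assertion, apply \eqref{e:psibound} to subsequences, with $K$ any number above the lower limit.
\end{proof}

\begin{lem}\label{l:strong}
Assume \eqref{e:static}, that $u_\e\to u$ in $L^2$, and that the fields $h_\e$ defined in \eqref{e:sys} are bounded in $L^2(\Omega)$. Then $u_\e\to u$ strongly in $H^1_{loc}(\Omega\setminus\{a_j\})$.
\end{lem}

\begin{proof}
1. We claim that $|u_\e|\to1$ locally uniformly away from the $a_j$. If not, then $|u_\e(x_\e)|\le1-\delta$ at points $x_\e$ in a compact set. The maps $w_\e(y)=u_\e(x_\e+\e y)$ satisfy $\Delta w_\e+(1-|w_\e|^2)w_\e\to0$ in $L^2_{loc}$. A subsequence converges locally uniformly to an entire solution $w$ with $|w(0)|\le1-\delta$, which has finite energy by \eqref{e:outside}. The Pohozaev identity gives $\int(1-|w|^2)^2=0$, a contradiction.

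2. On a small disc write $u_\e=m_\e e^{i\phi_\e}$, with $\phi_\e\rightharpoonup\phi$ in $H^1$. Then
\begin{gather*}
\dv(\eta_\e^2m_\e^2\nabla\phi_\e)=(iu_\e,h_\e),\\
\dv(\eta_\e^2\nabla m_\e)-\eta_\e^2m_\e|\nabla\phi_\e|^2+\frac{\eta_\e^2}{\e^2}(1-m_\e^2)m_\e=(e^{i\phi_\e},h_\e).
\end{gather*}
Let $\zeta$ be a cutoff. Test the first equation with $\zeta^2(\phi_\e-\phi)$ and the second with $\zeta^2(1-m_\e)$. Since $\eta_\e$ and $m_\e$ tend uniformly to one, we obtain $\zeta\nabla(\phi_\e-\phi)\to0$ and $\zeta\nabla m_\e\to0$ in $L^2$.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

We first confine the defects for a time that does not depend on $\e$. We then pass to the limit in the equations, and use Theorem~\ref{t:limit} to remove subsequences.

\subsection{Continuity of the Defect Paths}

\begin{prop}\label{p:paths}
Assume \eqref{e:data}. There is $\tau>0$, depending only on $K$, on a lower bound for $r_{a^0}$ and on the fixed data, with the following property. Every sequence $\e\to0$ has a subsequence along which
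\begin{equation}\label{e:bounds}
\sup_{t\le\tau}\|v_\e\|^2+\int_0^\tau\big(\|\nabla v_\e\|^2+\|h_\e\|^2\big)dt\le C,
\end{equation}
and $J(u_\e)\to\mu_{a(t)}$ in $\Wdot$ and $u_\e\to e^{i(\theta_{a(t)}+\psi(t))}$ in $L^2$, uniformly on $[0,\tau]$. Here $a$ is continuous and $\psi\in C_wH^1_0$.
\end{prop}

\begin{proof}
1. Since $\Sigma(u_\e)$ is bounded, \eqref{e:energy} gives
\begin{equation}\label{e:en2}
\frac12\|v_\e(t)\|^2+E_\e(u_\e(t))+\int_0^t\Big(\frac\nu2\|\nabla v_\e\|^2+\|h_\e\|^2\Big)\le\pi n\logep+K+Ct .
\end{equation}
Let $T_\e$ be the first time at which $\|J(u_\e)-\mu_{a^0}\|_{\Wdot}=\pi r_{a^0}/4$, or $T_\e=1$ if this does not happen before time one. Take any times $t_\e\le T_\e$. By (F1) and Lemma~\ref{l:flat}, along a subsequence $J(u_\e(t_\e))\to\mu_b$ with $\sum|b_j-a_j^0|\le r_{a^0}/4$.

Proposition~\ref{p:excess} then bounds $E_\e(u_\e(t_\e))-\pi n\logep$ from below. As the times were arbitrary, \eqref{e:bounds} holds on $[0,T_\e]$ for small $\e$. The proposition also shows that the limit points of $u_\e(t_\e)$ have the form $e^{i(\theta_b+\psi)}$ with $\|\nabla\psi\|\le C$.

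2. These pairs $(b,\psi)$ range in a set that is compact when $H^1_0$ carries the weak topology. The map $(b,\psi)\mapsto e^{i(\theta_b+\psi)}\in H^{-1}$ is continuous on this set. It is injective, because the Jacobian of the image is $\mu_b$. So its inverse is continuous. By compactness there is also $\sigma>0$, with the same dependence as $\tau$, such that
\[
\|e^{i(\theta_b+\psi)}-e^{i(\theta_{a^0}+\psi')}\|_{H^{-1}}\ge\sigma\quad\text{if}\quad\sum|b_j-a^0_j|=r_{a^0}/4,\quad\|\nabla\psi\|,\|\nabla\psi'\|\le C .
\]

3. Write $\p_tu_\e=-\dv(v_\e u_\e)+\xi(\curl v_\e)iu_\e+h_\e$. By \eqref{e:bounds},
\[
\|u_\e(t)-u_\e(s)\|_{H^{-1}}\le C|t-s|^{1/2}\qquad\text{on }[0,T_\e].
\]
With Step 2 this gives $\liminf T_\e\ge\min\{1,\sigma^2/C^2\}=:2\tau$. By Arzel\`a-Ascoli, a subsequence converges in $C([0,\tau];H^{-1})$. Steps 1 and 2, applied to arbitrary times $t_\e\to t$, give the remaining assertions.
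\end{proof}

Applying \eqref{e:outside} at arbitrary times $t_\e\to t$, we also obtain
\begin{equation}\label{e:unif}
\limsup_{\e\to0}\ \sup_{t\le\tau}\int_{\Omega_r(a(t))}e_\e(u_\e(t))<\infty\qquad\text{for every }r>0 .
\end{equation}

\subsection{The Limit Equations}

\begin{prop}\label{p:limit}
Along a further subsequence, $v_\e\to v$ in $C_w([0,\tau];H)$ and in $L^2_{t,x}$. With $u=e^{i(\theta_a+\psi)}$, the triple $(a,u,v)$ is a weak solution of the limit system on $[0,\tau]$.
\end{prop}

\begin{proof}
1. Fix $t_0$. Let $\varphi\in V$ be smooth and vanish near the points $a_j(t_0)$. By \eqref{e:mom}, \eqref{e:bounds} and \eqref{e:unif}, the function $\frac d{dt}\int v_\e\cdot\varphi$ is bounded in $L^2$ near $t_0$. Such fields are dense in $H$, as one sees from their stream functions, since points have zero capacity. So $t\mapsto\int v_\e\cdot\varphi$ is equicontinuous at $t_0$ for every $\varphi\in H$, and a subsequence converges in $C_wH$. The bound in $L^2_tV$ and the compactness of $V\subset H$ give convergence in $L^2_{t,x}$.

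2. We may assume that $h_\e\rightharpoonup h$ in $L^2_{t,x}$. Passing to the limit in $(iu_\e,h_\e)=\dv(\eta_\e^2j(u_\e))$ gives $\Delta\psi=(iu,h)$ off the paths. Points are removable for $H^1$ solutions, so this holds in all of $\Omega$ for almost every $t$, and $\psi\in L^2_tH^2$.

The first equation of \eqref{e:sys} passes to the limit:
\[
\p_tu+v\cdot\nabla u-\xi(\curl v)iu=h .
\]
All its terms are integrable and $|u|=1$, so $(u,h)=0$. This proves \eqref{e:limu}.

3. Let $\mathcal K\subset\Omega\times[0,\tau]$ be compact and disjoint from the paths, with time slices $\mathcal K_t$. The functions $t\mapsto\int_{\mathcal K_t}|\nabla u_\e-\nabla u|^2$ are uniformly bounded, by \eqref{e:unif}. By Lemma~\ref{l:strong}, their products with the indicator of $\{\|h_\e(t)\|\le M\}$ tend to zero pointwise. The remaining times have measure at most $C/M^2$. Hence $\nabla u_\e\to\nabla u$ in $L^2(\mathcal K)$.

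Finally, $e_\e/\logep\rightharpoonup\pi\sum\delta_{a_j(t)}$ for each $t$, with bounded mass. We can therefore pass to the limit in \eqref{e:mom} for the test fields of Definition~\ref{d:weak}, which gives \eqref{e:limv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:limit}, the limit in Proposition~\ref{p:limit} does not depend on the subsequence, and it satisfies $a\in H^1$ and \eqref{e:law}. So the whole family converges on $[0,\tau]$.

By \eqref{e:en2}, the hypotheses \eqref{e:data} hold again at any time $t$ that has been reached, with $K+Ct$ in place of $K$. We repeat the argument up to a maximal time $T_*$. The step $\tau$ depends only on this constant and on a lower bound for $r_{a(t)}$. Thus $T_*<\infty$ forces $r_{a(t)}\to0$.

By \eqref{e:psibound}, $W(a(t))\le K+C_0+Ct$. If all degrees are equal, then $W(a)\to\infty$ as $r_a\to0$, by \cite[Theorem I.10]{BBH}. In that case $T_*=\infty$.
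\end{proof}

\begin{cor}\label{c:move}
Let $\Sigma=0$. If $a^0$ is not a critical point of $W(a)+\pi\sum Q(a_j)$, then the path $a$ in Theorem~\ref{t:main} is not constant.
\end{cor}

\begin{proof}
Suppose $a\equiv a^0$. Then $T_*=\infty$, and \eqref{e:energy} with Proposition~\ref{p:excess} gives $\int_0^\infty(\|\nabla v\|^2+\|\Delta\psi\|^2)\,dt<\infty$. Translate a test field in \eqref{e:limv} to times tending to infinity. For $\varphi$ constant near each $a_j$ we get
\[
\int\nabla\theta_a\otimes\nabla\theta_a:\nabla\varphi=\pi\sum\nabla Q(a_j)\cdot\varphi(a_j).
\]
The left side equals $-\sum\nabla_{a_j}W\cdot\varphi(a_j)$; see \cite[Chapter VIII]{BBH}. So $a^0$ is a critical point.
\end{proof}

\section{Proof of Theorem~\ref{t:limit}}

\subsection{Estimates Near a Defect}

For a function $w$ on an interval $I$ with values in $L^2(\Omega)$, set
\[
[w]^2=\int_0^{|I|}\int_{I\cap(I-\tau)}\|w(t+\tau)-w(t)\|^2\,dt\,\frac{d\tau}{\tau^2}.
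\]
Expansion in a cosine series on $I$ gives
\begin{equation}\label{e:half}
[w]^2\le C\|w\|_{L^2(I;V)}\|\p_tw\|_{L^2(I;V')} .
\end{equation}
We also use the description of $H^1(I)=B^1_{2,2}(I)$ by second differences \cite[Section 4.4]{Tri}: if the right side below is finite, then $\beta\in H^1(I)$ and
\begin{equation}\label{e:second}
\|\dot\beta\|^2_{L^2}\le C\|\beta\|^2_{L^2}+C\iint_{\tau>0,\ t\pm\tau\in I}|\beta(t+\tau)-2\beta(t)+\beta(t-\tau)|^2\,dt\,\frac{d\tau}{\tau^3}.
\end{equation}
Here $C$ depends only on upper and lower bounds for $|I|$.

Our test functions have the form $\gamma y$, where $y=x-x_0$ and $\gamma$ is radial in $y$ and supported in $\{r<|y|<2r\}$. For $|b-x_0|<r$, in complex notation,
\[
\alpha_b-\alpha_{x_0}=-\operatorname{Im}\sum_{m\ge1}\frac1m\Big(\frac{b-x_0}y\Big)^m .
\]
Only the first term survives integration against $\gamma y$. Differentiating the result in $b$, we find, for $\lambda\in\R^2$,
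\begin{equation}\label{e:moments}
\int(\alpha_b-\alpha_{x_0})\,\gamma y=\frac12(b-x_0)^\perp\int\gamma,\qquad\int(\lambda\cdot\nabla\alpha_b)\,\gamma y=-\frac12\lambda^\perp\int\gamma .
\end{equation}
These identities and \eqref{e:force} are exact wherever the defect lies in the inner disc. This lets us use fixed test functions without knowing that the path is differentiable.

\begin{prop}\label{p:key}
Let $I$ be a compact interval, $d=\pm1$, $0<r_1\le1$ and $2r_1^2\le|I|$. Let $b,\beta,m:I\to\R^2$ be continuous, with $B_{3r_1}(b(t))\subset\Omega$ and
\[
|b(t)-b(s)|\le\tfrac12|t-s|^{1/2},\quad|m(t)-m(s)|\le\Lambda|t-s|^{1/2}\qquad\text{for }|t-s|\le r_1^2 .
\]
Let $w\in C_wL^2\cap L^2_tH^1$, $\phi\in C_wH^1\cap L^2_tH^2$ and $f,F\in L^2_{t,x}$. Suppose that for all $t_0\in I$ and $r\le r_1$, with $y=x-b(t_0)$, we have on $I\cap\{|t-t_0|\le r^2\}$
\begin{align}
\frac d{dt}\Big[\int\phi\,\gamma y+\frac m2\int\gamma|y|^2+\frac d2\beta^\perp\int\gamma\Big]&=\int(f-d\,w\cdot\nabla\alpha_b)\,\gamma y,\label{e:H1}\\
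\frac d{dt}\int w\cdot\varphi&=\int(F+d\,\nabla\alpha_b\odot\nabla\phi):\nabla\varphi,\label{e:H2}
\end{align}
for all smooth radial $\gamma$ supported in $\{r<|y|<2r\}$, and all smooth divergence-free $\varphi$ supported in $\{|y|<2r\}$ and constant on $\{|y|<r\}$. Put $\rho=|x-b(t)|$ and
\[
\mathcal G=|\nabla w|^2+|\nabla^2\phi|^2+|f|^2+|F|^2,\qquad D^2=\iint_{\rho<3r_1}\mathcal G .
\]
Then, with an absolute constant $C$,
\begin{equation}\label{e:hardy}
\iint_{\rho<r_1}\frac{|\nabla\phi|^2}{\rho^2}\le C\big(D^2+\Lambda^2r_1^2|I|\big).
\end{equation}
If also $[w]<\infty$, then $\beta\in H^1(I)$, and with $C$ as in \eqref{e:second},
\begin{gather}
\|\dot\beta\|_{L^2}\le C\big(D+[w]+r_1^{-2}\|\beta\|_{L^2}\big),\label{e:speed}\\
\lim_{r\to0}\int_I\fint_{B_r(b(t))}|w-\dot\beta|^2=0 .\label{e:trace}
\end{gather}
\end{prop}

\begin{proof}
1. Set $D_r(t)^2=\int_{\rho<3r}(\rho/r)\,\mathcal G\,dx$. By Fubini's theorem and dominated convergence,
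\begin{equation}\label{e:square}
\int_0^{r_1}\|D_r\|^2_{L^2(I)}\frac{dr}r\le3D^2,\qquad\lim_{r\to0}\|D_r\|_{L^2(I)}=0 .
\end{equation}
Fix $t_0$ and $r$, and let $A=\{r<|y|<2r\}$. For $|t-t_0|\le r^2$ we have $r/2\le\rho\le5r/2$ on $A$, so $\int_A\mathcal G\le2D_r^2$. Let $\bar w(t)$ and $Z(t)$ be the means of $w$ and $\nabla\phi$ over $A$, and $\bar\phi(t)$ the mean of $\phi$. Poincar\'e's inequality gives
\[
\|w-\bar w\|_{L^2(A)}+\|\nabla\phi-Z\|_{L^2(A)}+r^{-1}\|\phi-\bar\phi-Z\cdot y\|_{L^2(A)}\le CrD_r .
\]
By rescaling two fixed profiles, choose $\gamma_0,\gamma_1$ with $|\gamma_i|\le Cr^{-2}$ and
\[
\int\gamma_0=2,\quad\int\gamma_0|y|^2=0,\qquad\int\gamma_1=0,\quad\int\gamma_1|y|^2=2r^2 .
\]
Then \eqref{e:H1} and \eqref{e:moments} become
\begin{align}
\frac d{dt}\big[\beta+O(r^2D_r)\big]&=\bar w+O(D_r),\label{e:m0}\\
\frac d{dt}\big[r^2(Z+m)+O(r^2D_r)\big]&=O(D_r).\label{e:m1}
\end{align}

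Next use $\varphi=-\nabla^\perp(\chi(y/r)\,y\cdot\lambda^\perp)$ in \eqref{e:H2}, where $|\lambda|=1$. This field equals $\lambda$ on $\{|y|<r\}$. Integration by parts and the Cauchy-Schwarz inequality give
\[
\Big|\int w\cdot\varphi\Big|\le Cr\int_{\rho<3r}|\nabla w|\le Cr^2D_r .
\]
So by \eqref{e:force},
\begin{equation}\label{e:m2}
\frac d{dt}\,O(r^2D_r)=-2\pi d\,Z^\perp\cdot\lambda+O(D_r).
\end{equation}

2. We prove \eqref{e:hardy}. Let $I_0\subset I$ be an interval of length $r^2$ with endpoint $t_0$. Choose $\zeta\in C_c^\infty(I_0)$ with $\int\zeta=1$ and $r^2|\zeta|+r^4|\zeta'|\le C$. Testing \eqref{e:m2} with $\zeta$ gives $|\int\zeta Z\,dt|\le C\fint_{I_0}D_r$. By \eqref{e:m1},
\[
|Z(t)-Z(t_0)|\le C\Big(D_r(t)+D_r(t_0)+\fint_{I_0}D_r+\Lambda r\Big)\qquad\text{for }t\in I_0 .
\]
Averaging this against $\zeta$ bounds $Z(t_0)$, and hence
\[
\frac1r\|\nabla\phi(t_0)\|_{L^2(r<\rho<2r)}\le C\Big(D_r(t_0)+\frac1{r^2}\int_{I\cap\{|t-t_0|\le r^2\}}D_r+\Lambda r\Big).
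\]
Square this, integrate against $dt_0\,dr/r$, and use \eqref{e:square}.

3. We prove \eqref{e:speed}. Let $\tau=r^2$. By \eqref{e:m0}, for $s<s'$ within $\tau$ of $t_0$,
\begin{equation}\label{e:incr}
\Big|\beta(s')-\beta(s)-\int_s^{s'}\bar w\Big|\le C\tau\big(D_r(s)+D_r(s')\big)+C\int_s^{s'}D_r .
\end{equation}
Apply this on $[t_0-\tau,t_0]$ and on $[t_0,t_0+\tau]$, and subtract. Since $|\bar w(s+\tau)-\bar w(s)|\le Cr^{-1}\|w(s+\tau)-w(s)\|$, integration in $t_0$ yields
\[
\int|\beta(t_0+\tau)-2\beta(t_0)+\beta(t_0-\tau)|^2dt_0\le C\tau^2\|D_r\|_{L^2(I)}^2+C\tau\int\|w(s+\tau)-w(s)\|^2ds .
\]
By \eqref{e:square}, the range $\tau\le r_1^2$ contributes at most $C(D^2+[w]^2)$ to \eqref{e:second}. The range $\tau>r_1^2$ contributes at most $Cr_1^{-4}\|\beta\|^2_{L^2}$.

4. Finally, apply \eqref{e:incr} on $[t_0,t_0+\tau]$, or on $[t_0-\tau,t_0]$ when $t_0$ is in the right half of $I$. As a function of $t_0$, the difference between $\bar w(t_0)$ and the difference quotient of $\beta$ has squared $L^2(I)$ norm at most
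\[
C\|D_r\|^2_{L^2(I)}+C\int_0^\tau\int\|w(t+\sigma)-w(t)\|^2dt\,\frac{d\sigma}{\sigma^2}.
\]
This tends to zero with $r$. The difference quotients converge to $\dot\beta$ in $L^2(I)$. Also $\fint_{B_r(b(t_0))}|w-\bar w|^2\le C\int_{\rho<2r}|\nabla w|^2$ at time $t_0$, and the right side tends to zero in $L^1(I)$. This proves \eqref{e:trace}.
\end{proof}

\subsection{Defect Dynamics}

Let $(a,u,v)$ be a weak solution on $[0,T]$. Fix $0<r_*\le\min_tr_{a(t)}$, and let $\Psi$, $\F$ and $\rho$ be as in Section~\ref{s:ref}. Ladyzhenskaya's inequality gives $v,\nabla\psi\in L^4_{t,x}$, and therefore
\[
f_0:=\Delta\psi+\xi\curl v-v\cdot\nabla\psi\in L^2_{t,x},\qquad\p_tu=iu(f_0-v\cdot\nabla\theta_a).
\]
Off the paths, $u$ is thus locally $H^1$ in space-time, so it has local $H^1$ liftings \cite{BZ}. Such a lifting differs from $\theta$ by a continuous function of $t$ with values in $2\pi\mathbb Z$, that is, by a constant. Hence
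\begin{equation}\label{e:phase}
\p_t\theta+v\cdot\nabla\theta=\Delta\theta+\xi\curl v\qquad\text{where }\rho>0 .
\end{equation}

\begin{lem}\label{l:holder}
We have $|a(t)-a(s)|=o(|t-s|^{1/2})$ as $t-s\to0$, uniformly on $[0,T]$.
\end{lem}

\begin{proof}
Let $\tau=t-s>0$ be small, $\delta=|a_j(t)-a_j(s)|>0$ and $B=B_{2\delta}(a_j(s))$. Rescale $B$ to unit size. The pairs $(u(s),u(t))$ then lie in a compact subset of $L^1\times L^1$, because the regular parts of their phases have bounded Dirichlet integrals. In every pair of this set the two singularities are at a fixed distance, so the two maps differ. Thus $\int_B|u(t)-u(s)|\ge c\delta^2$.

On the other hand, $|\p_tu|\le|f_0|+C|v|/\rho$ and $\|1/\rho\|_{L^{4/3}(B)}\le C\delta^{1/2}$. Therefore
\[
c\delta^2\le C\delta\tau^{1/2}\|f_0\|_{L^2(\Omega\times(s,t))}+C\delta^{1/2}\tau^{3/4}\|v\|_{L^4(\Omega\times(s,t))}.
\]
Both norms tend to zero with $\tau$, uniformly in $s$.
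\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{t:limit}]
1. Fix $j$, and take $r_1\le r_*/3$ small. We apply Proposition~\ref{p:key} with
\[
d=d_j,\quad b=\beta=a_j,\quad m=k_j(a_j),\quad w=v,\quad\phi=\Psi .
\]
Lemma~\ref{l:holder} gives the hypotheses on $b$ and $m$. Testing \eqref{e:phase} with $\gamma y$ and using \eqref{e:moments} gives \eqref{e:H1}, with $f=\Delta\Psi+\xi\curl v-v\cdot(k_j+\nabla\Psi)$ near $a_j$. Equation \eqref{e:H2} follows from \eqref{e:F}, since $\F-d_j\nabla\alpha_{a_j}\odot\nabla\Psi$ is square integrable near $a_j$.

By \eqref{e:hardy}, $\nabla\Psi/\rho\in L^2_{t,x}$. This is \eqref{e:balance}, and it implies $\F\in L^2_{t,x}$.

2. We claim that
\begin{equation}\label{e:allphi}
\frac d{dt}\int v\cdot\varphi=\int\F:\nabla\varphi\qquad\text{for all }\varphi\in V .
\end{equation}
It suffices to treat $\varphi=\nabla^\perp G$ with $G\in C_c^\infty(\Omega)$. Let $a^r$ be the mollification of $a$ at time scale $r^2$. By Lemma~\ref{l:holder}, $|a^r-a|\le r/2$ and $|\dot a^r|\le C/r$ for small $r$. Let $G_j$ be the first-order Taylor polynomial of $G$ at $a_j^r(t)$, and set
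\[
\varphi_r=\nabla^\perp\Big(G-\sum_j\chi\Big(\frac{x-a_j^r}r\Big)(G-G_j)\Big).
\]
This field is constant in $x$ near the paths and equals $\varphi$ outside $\{\rho<3r\}$. Inside that set,
\[
|\varphi_r-\varphi|\le Cr,\qquad|\nabla\varphi_r|\le C,\qquad|\p_t\varphi_r|\le C/r .
\]
In particular $|\int v\cdot\p_t\varphi_r|\le C\|v\|_{L^2(\rho<3r)}$, which tends to zero in $L^1(0,T)$. Multiply $\varphi_r$ by a test function of $t$, insert it in \eqref{e:limv}, and let $r\to0$. This gives \eqref{e:allphi}.

3. By \eqref{e:allphi} and \eqref{e:half}, $[v]<\infty$. Now \eqref{e:speed} and \eqref{e:trace} give $a\in H^1(0,T)$ and \eqref{e:law}.
\end{proof}

We can now write \eqref{e:phase} as
\begin{equation}\label{e:Psi}
\p_t\Psi+\vt_a'[\dot a]+v\cdot\nabla\vt_a+v\cdot\nabla\Psi=\Delta\Psi+\Delta\vt_a+\xi\curl v .
\end{equation}
So $(v,\Psi,a)$ solves \eqref{e:lin} with square integrable $f$ and $F$. By Proposition~\ref{p:lin},
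\begin{equation}\label{e:cont}
v,\ \nabla\Psi\in C([0,T];L^2).
\end{equation}

\subsection{Uniqueness}

To compare two solutions we move the defects of one onto those of the other. This change of variables is familiar from fluid-solid problems \cite{IW,GS}. The pressure need not be square integrable, so we leave the locally harmonic part of the velocity untransformed, in the spirit of \cite{Wolf}.

\begin{proof}[Proof of the second part of Theorem~\ref{t:limit}]
Let $(a,u,v)$ and $(\hat a,\hat u,\hat v)$ have the same data, with $a(0)=a^0$. Use one $r_*$ for both, and put $c=a-\hat a$. By continuity and a shift of time, it suffices to show that they agree on some interval $[0,\delta]$.

We will choose $r_0\le r_*/4$ first and $\delta$ afterwards, with $|a-a^0|,|\hat a-a^0|\le r_0/2$ on $[0,\delta]$. Constants $C$ are independent of $r_0$ and $\delta$, while $C'$ may depend on $r_0$. Let
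\[
U_0=\bigcup_jB_{4r_0}(a^0_j),\qquad U=\bigcup_jB_{2r_*}(a_j^0).
\]

1. For each $t$, let $\Phi$ be the time-one map of the vector field
\[
\sum_j\nabla^\perp\Big(\chi\Big(\frac{x-a^0_j}{2r_0}\Big)(x-a^0_j)\cdot c_j^\perp(t)\Big).
\]
It preserves area, it is the identity outside $U_0$, and it equals $x-c_j$ on $B_{r_0}(a_j^0)$. In particular $\Phi(a_j)=\hat a_j$. The field $X=-(D\Phi)^{-1}\p_t\Phi$ is divergence-free and supported in $U_0$. By scaling and smooth dependence on $c$,
\[
|D\Phi|\le C,\qquad|X|\le C|\dot c|,\qquad\|\Phi-\mathrm{id}\|_{C^3}\le C'|c| .
\]
For a vector field $\varphi$ let $P\varphi=(D\Phi)^{-1}\varphi\circ\Phi$. If $\varphi$ is divergence-free, then so is $P\varphi$, and
\[
(\p_tP)\varphi=-[X,P\varphi]=-\dv(P\varphi\otimes X-X\otimes P\varphi).
\]

2. Fix $\chi_U\in C_c^\infty(\Omega)$ equal to one on $U$, and define
\[
v^\flat=\nabla^\perp\Big(\frac1{2\pi}\log|\cdot|*(\chi_U\curl\hat v)\Big).
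\]
The map $\hat v\mapsto v^\flat$ is bounded on $H^s(\Omega)$ for $s=-1,0,1$, and it annihilates gradients. So $v^\flat\in C_tL^2\cap L^2_tH^1$, and $\p_tv^\flat\in L^2_tH^{-1}$ by \eqref{e:allphi}. The distribution $\p_tv^\flat+\dv\hat\F$ is curl-free in $U$. Hence
\[
\p_tv^\flat=-\dv\hat\F-\nabla p^\flat\quad\text{in }U,\qquad\text{with }p^\flat\in L^2(U\times(0,T)).
\]
The field $\hat v-v^\flat$ is harmonic in $U$, so $z=(P-I)(\hat v-v^\flat)$ satisfies $\|z\|_{C^2}\le C'|c|$. We set
\[
w=v-\hat v-(P-I)v^\flat=v-P\hat v+z,\qquad\phi=\Psi-\hat\Psi\circ\Phi,
\]
and we define $\beta$ by $\beta(0)=0$ and $\dot\beta_j=\dot c_j+z(a_j(t),t)$. The triple $(w,\phi,\beta)$ vanishes at $t=0$. It has the regularity required in \eqref{e:lin}, because $\Phi$ is a translation near each defect.

3. We derive the equations for this triple. Let $\mathcal R$ denote any term with $\|\mathcal R(t)\|\le C'|c(t)|M(t)$, where
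\[
M=1+|\dot{\hat a}|+\|\nabla v\|+\|\nabla\hat v\|+\|\nabla^2\Psi\|+\|\nabla^2\hat\Psi\|+\|\hat\F\|+\|p^\flat\|_{L^2(U)}\in L^2(0,T).
\]
Near each defect the singular parts of $\vt_a$ and $\vt_{\hat a}\circ\Phi$ agree exactly. Therefore
\[
\|\vt_a-\vt_{\hat a}\circ\Phi\|_{C^2}\le C'|c|,\qquad\vt'_{\hat a}[\dot{\hat a}]\circ\Phi=\vt_a'[\dot{\hat a}]+\mathcal R .
\]
Differentiation commutes with composition by $\Phi$, up to terms with coefficients $O(|c|)$ that vanish on the discs $B_{r_0}(a^0_j)$. Also $-z\cdot\nabla\vt_a=\vt_a'[\dot\beta-\dot c]+\mathcal R$, by \eqref{e:vtprime}.

Compose \eqref{e:Psi} for $\hat\Psi$ with $\Phi$, and subtract it from \eqref{e:Psi} for $\Psi$. We obtain the second equation of \eqref{e:lin} with
\begin{equation}\label{e:f}
f=(X-w)\cdot\nabla(\hat\Psi\circ\Phi)-v\cdot\nabla\phi+\mathcal R .
\end{equation}

For $\varphi\in V$ let $P^*\varphi=((D\Phi)^{-T}\varphi)\circ\Phi^{-1}$. Then $(P^*-I)\varphi\in H^1_0(U)$, and Step 2 gives
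\[
\frac d{dt}\int\big(\hat v+(P-I)v^\flat\big)\cdot\varphi=\int\hat\F:\nabla P^*\varphi+\int_Up^\flat\dv P^*\varphi+\int(\p_tP)v^\flat\cdot\varphi .
\]
The first two terms on the right add up to $\int(\hat\F\circ\Phi+\mathcal R):\nabla\varphi$. The third is at most $C|\dot c|\,\|v^\flat\|_{L^2(U_0)}\|\nabla\varphi\|$.

Now compare $\F$ with $\hat\F\circ\Phi$ in \eqref{e:F}, using $|u-\hat u\circ\Phi|\le|\phi|+C'|c|$. We obtain the first equation of \eqref{e:lin} with
\begin{equation}\label{e:Fdiff}
\begin{split}
|F|&\le C\big(|v|+|\hat v\circ\Phi|\big)|w|+C\big(|\nabla\Psi|+|\nabla\hat\Psi|\circ\Phi\big)|\nabla\phi|\\
&\quad+C|\phi|+C|X|\,|v^\flat\circ\Phi|+|\mathcal R| .
\end{split}
\end{equation}

4. Let $\mathcal C=\|\dot c\|_{L^2(0,\delta)}$, so that $|c|\le\delta^{1/2}\mathcal C$. Write $o(1)$ for quantities that vanish as $\delta\to0$ with $r_0$ fixed. The terms $\mathcal R$ and $\dot\beta-\dot c$ have norms $o(1)\mathcal C$.

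By Ladyzhenskaya's inequality, $w$ and $\nabla\phi$ have $L^4_{t,x}$ norms at most $C\mathcal N$. The factors that multiply them in \eqref{e:f} and \eqref{e:Fdiff} have $L^4_{t,x}$ norms $o(1)$. The terms containing $X$ have norm at most $C\sigma\mathcal C$, where
\[
\sigma=\sup_{t\le T}\big(\|\nabla\hat\Psi\|_{L^2(U_0)}+\|v^\flat\|_{L^2(U_0)}\big).
\]
By \eqref{e:cont}, $\sigma\to0$ as $r_0\to0$. Proposition~\ref{p:lin} now gives
\[
\mathcal N+\mathcal C\le(C\sigma+o(1))(\mathcal N+\mathcal C).
\]
Choose $r_0$ with $C\sigma\le\frac12$, and then $\delta$ small. It follows that $\mathcal N=\mathcal C=0$, so the two solutions agree on $[0,\delta]$.
\end{proof}

\appendix

\section{Estimates on the linearized system}\label{s:app}

The proof below uses Proposition~\ref{p:key}, but no other result of Section 4.

\begin{proof}[Proof of Proposition~\ref{p:lin}]
1. We first prove an energy estimate. Let $\mathcal E=\frac12(\|w\|^2+\|\nabla\phi\|^2)$. We claim that, for $s<t$,
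\begin{equation}\label{e:linen}
\begin{split}
&\Big|\mathcal E(t)-\mathcal E(s)+\int_s^t\big(\nu\|\nabla w\|^2+\|\Delta\phi\|^2\big)\Big|\\
&\qquad\le C\int_s^t\Big(\|F\|\|\nabla w\|+\|f\|\|\Delta\phi\|+\big(|\dot\beta|+\|w\|\big)\|\nabla\phi\|\Big).
\end{split}
\end{equation}
Since $|\nabla\vt_a|\le C/\rho$, we have $\p_tw\in L^2_tV'$. Hence $w\in C_tH$, and we may test the first equation of \eqref{e:lin} with $w$.

Away from the paths, $\p_t\phi\in L^2_{t,x}$. We multiply the second equation by $-\dv G$, where
\[
G=\zeta_r\nabla\phi,\qquad\zeta_r=1-\sum_j\chi\Big(\frac{x-a_j(t)}r\Big).
\]
Put $\omega_r(t)=\|\nabla\phi/\rho\|_{L^2(r<\rho<2r)}$. The numbers $\|\omega_{2^{-k}}\|^2_{L^2_t}$ are summable. So we can let $r\to0$ along a sequence with $|\log r|^{1/2}\|\omega_r\|_{L^2_t}\to0$. The term containing $\p_t\zeta_r$ is at most $C|\dot a|\,\omega_r\|\nabla\phi\|$. The terms in which $\nabla\zeta_r\cdot\nabla\phi$ multiplies $\Delta\phi+\xi\curl w+f$ are at most $C\omega_r$ times a function in $L^2_t$. All of these vanish in the limit. Two singular terms remain.

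For the first, let $S=\nabla\vt_a$. We have
\[
\dv(S\odot G)=S\dv G+G\,\Delta\vt_a+\nabla(S\cdot G)+(\curl G)S^\perp,
\]
and therefore
\[
-\int(w\cdot S)\dv G=\int(S\odot G):\nabla w+\int\Delta\vt_a\,G\cdot w+\int(\curl G)\,S^\perp\cdot w .
\]
Since $\curl G=\nabla^\perp\zeta_r\cdot\nabla\phi$, the last integral is at most
\[
C\omega_r\,r^{-1}\|w\|_{L^2(\rho<2r)}\le C\omega_r|\log r|^{1/2}\|\nabla w\|,
\]
which tends to zero in $L^1_t$. The middle integral is at most $C\|w\|\|\nabla\phi\|$. The first converges to $\int(\nabla\vt_a\odot\nabla\phi):\nabla w$, which cancels the same term in the equation for $w$. The two terms containing $\xi$ cancel as well.

The second singular term is $\int\zeta_r\nabla\vt_a'[\dot\beta]\cdot\nabla\phi$. Let $\chi_j=\chi(2(x-a_j)/r_*)$ and $q_j=\dot\beta_j\cdot\nabla\alpha_{a_j}$. By \eqref{e:vtprime}, up to an error $C|\dot\beta|\|\nabla\phi\|$, this term is a signed sum of the integrals
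\[
\int\zeta_r\chi_j\nabla q_j\cdot\nabla\phi=-\int\phi\,\nabla q_j\cdot\nabla(\zeta_r\chi_j).
\]
Here we used that $q_j$ is harmonic away from $a_j$. Its radial derivative has mean zero on circles about $a_j$. We may therefore subtract from $\phi$ its mean on each of the two annuli where $\nabla(\zeta_r\chi_j)\ne0$. This gives the bound $C|\dot\beta|(\|\nabla\phi\|+\omega_r)$, and \eqref{e:linen} follows.

In particular $\mathcal E$ is continuous. As $\phi$ is weakly continuous in $H^1_0$ and $w\in C_tH$, we get $\phi\in C_tH^1_0$.

2. Now assume zero initial data and $\delta\le1$. Since $\|\nabla^2\phi\|\le C\|\Delta\phi\|$ for $\phi\in H^2\cap H^1_0$, estimate \eqref{e:linen} yields
\begin{equation}\label{e:N}
\mathcal N\le C\big(\|f\|_{L^2_{t,x}}+\|F\|_{L^2_{t,x}}\big)+C\delta^{1/2}\big(\|\dot\beta\|_{L^2_t}+\mathcal N\big).
\end{equation}

3. It remains to bound $\dot\beta$. Extend $w,\phi,\beta,f,F$ by zero, and $a$ by $a(0)$, to $I=[-1,\delta]$. Then \eqref{e:lin} holds on $I$. Since $a\in H^1$, the paths satisfy the hypothesis of Proposition~\ref{p:key} for all small $r_1$, uniformly in $\delta$. Let $\delta\le r_1^2$, and put
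\[
\mathcal M=\mathcal N+\|f\|_{L^2_{t,x}}+\|F\|_{L^2_{t,x}}+r_1\|\dot\beta\|_{L^2_t}.
\]
By \eqref{e:vtprime} and \eqref{e:moments}, the identities \eqref{e:H1} and \eqref{e:H2} hold near $a_j$ with $b=a_j$, with $\beta_j$ in place of $\beta$, and with $m=0$. The forcing terms are
\[
f+\Delta\phi+\xi\curl w-w\cdot k_j+O(|\dot\beta|)\quad\text{and}\quad F-\nu\nabla w+\xi\Delta\phi\,\J+k_j\odot\nabla\phi .
\]
Thus $D\le C\mathcal M$, with $C$ independent of $r_1$.

On $\{\rho>r_1\}$ the $L^2_{t,x}$ norm of $\nabla\phi/\rho$ is at most $r_1^{-1}\delta^{1/2}\mathcal N\le\mathcal N$. With \eqref{e:hardy}, this gives $\|\nabla\phi/\rho\|_{L^2_{t,x}}\le C\mathcal M$. Hence $\|\p_tw\|_{L^2_tV'}\le C\mathcal M$, and $[w]\le C\mathcal M$ by \eqref{e:half}. Finally, \eqref{e:speed} and $\|\beta\|_{L^2}\le\delta\|\dot\beta\|_{L^2}$ give
\[
\|\dot\beta\|_{L^2_t}\le C\big(\mathcal N+\|f\|_{L^2_{t,x}}+\|F\|_{L^2_{t,x}}\big)+C\big(r_1+r_1^{-2}\delta\big)\|\dot\beta\|_{L^2_t}.
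\]
Fix $r_1$, and then $\delta_0$, so that the last term can be absorbed. Combining the result with \eqref{e:N} and decreasing $\delta_0$ completes the proof.
\end{proof}

\end{document}
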